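\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ep}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}

\begin{document}
\title{Lipschitz coordinates on geodesic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every geodesic metric space homeomorphic to a closed surface admits a Lipschitz homeomorphism onto a Riemannian surface. The corresponding statement in dimension three is known to be false. As an application, Ahlfors $2$-regular, linearly locally contractible surfaces, which need not have bi-Lipschitz charts, always have Lipschitz ones.
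\end{abstract}

\section{Introduction}

The parameterization problem asks how regular a homeomorphism between a metric manifold and a smooth one can be made. In dimension two there is a rich theory of maps that control shapes. An Ahlfors $2$-regular, linearly locally contractible sphere is quasisymmetric to $\Sp^2$ \cite{BK}, and a local form of this result holds on all surfaces \cite{Wi}. Quasiconformal and weakly quasiconformal parameterizations exist under much weaker hypotheses \cite{Ra,MW,NR}. Controlling distances is harder. Laakso \cite{La} and Bishop \cite{Bi}, answering questions of Heinonen and Semmes \cite{HS}, showed that Ahlfors $2$-regular, linearly locally contractible surfaces need not have bi-Lipschitz parameterizations.

Here we consider the one-sided problem: does a geodesic manifold $X$ admit a \emph{Lipschitz} homeomorphism onto a Riemannian manifold? The classical counterexamples to bi-Lipschitz parameterization in higher dimensions already fail this test. They are the double suspension $5$-spheres, by an observation of Siebenmann and Sullivan \cite{SS} (see also \cite{He}), and the three-dimensional examples of Semmes \cite{Se2}. Each contains a compact set of Hausdorff dimension less than $\dim X-2$ whose complement is not simply connected, and no Lipschitz homeomorphism onto a sphere or a Euclidean space can accommodate such a set. This obstruction has no counterpart on surfaces, while the arguments of Laakso and Bishop use both halves of the bi-Lipschitz condition. We have not found the two-dimensional question stated in print, but to our knowledge it has been open even for Ahlfors $2$-regular, linearly locally contractible spheres.

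We answer it for all geodesic surfaces.

\begin{theorem}\label{main}
Let $X$ be a geodesic, or merely quasiconvex, metric space homeomorphic to a closed Riemannian surface $M$. Then there is a Lipschitz homeomorphism from $X$ onto $M$. In fact, every homeomorphism from $X$ onto $M$ is a uniform limit of Lipschitz homeomorphisms.
\end{theorem}

Nothing is assumed about Hausdorff measure or doubling, and $X$ may have infinite Hausdorff dimension. Quasiconvexity cannot be omitted (Proposition \ref{example}). We obtain no modulus of continuity for the inverse map, but we do control the Lipschitz constant: an $L$-Lipschitz monotone map on a geodesic surface is a uniform limit of $(L+\ep)$-Lipschitz homeomorphisms. This is Theorem \ref{approx}.

The difficulty lies in injectivity. Lipschitz maps close to a given homeomorphism are easy to find \cite[Section 2.1]{BMW}, and Guth \cite{Gu} estimated the best Lipschitz constant of a degree one map from a Riemannian sphere to $\Sp^2$. A compact space of finite Hausdorff dimension has a Lipschitz embedding in a Euclidean space of large dimension \cite{LD}, but general position is of no use in codimension zero. The homeomorphisms of \cite{BK} are in general only H\"older continuous. Theorem \ref{approx} is a Lipschitz form of the approximation theorem of Youngs \cite{Yo}; for Sobolev maps with smooth source, such a theorem is due to Iwaniec and Onninen \cite{IO}.

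The proof runs as follows. We first fill a convex cell by minimizing a functional over Lipschitz maps with given boundary values. A minimizer has no caps that could be cut off, and this forces it to be monotone. Filling the faces of a triangulation in this way gives Lipschitz monotone maps with small fibers, but with Lipschitz constants that blow up as the fibers shrink. To keep the constants bounded, we observe that the large fibers of a Lipschitz monotone map lie over a rectifiable set. At most points of that set we open a very thin slit, and spread the large fibers across it. The set that remains has small length. Over it we may use a map with an arbitrary Lipschitz constant, because a homeomorphism of $M$ with Lipschitz constant close to one contracts a neighborhood of it as strongly as we wish.

The first step adapts known ideas. That minimizers are saddle maps, and that saddle maps with convex boundary values are monotone, goes back to the Rad\'o--Kneser--Choquet theorem, and was developed for metric targets by Petrunin and Stadler \cite{PS1,PS2}. We prove the version that we need, in which the source is an arbitrary geodesic surface.

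\section{Application to Lipschitz charts}\label{app}

A metric space is locally quasiconvex if each point has a neighborhood $U$ and a constant $C$ such that any $x,y\in U$ are joined by a path of length at most $Cd(x,y)$. We localize Theorem \ref{main} by cutting out a Jordan domain and doubling it, as Wildrick \cite{Wi} does for quasisymmetric maps.

\begin{corollary}\label{local}
Every point of a locally quasiconvex metric surface has a neighborhood that admits a Lipschitz homeomorphism onto the open unit disk. In particular, this holds on every proper metric surface that is locally Ahlfors $2$-regular and locally linearly locally contractible.
\end{corollary}

\begin{proof}
The surfaces in the second statement are locally quasiconvex by \cite[Section 4.2]{Wi}. For the first, we may pass to the length metric, which is locally bi-Lipschitz to the given one. By local compactness, nearby points are then joined by geodesics.

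Given a point $z$, the construction in Lemma \ref{graph} below yields a finite graph with geodesic edges, lying in a planar neighborhood of $z$ and missing $z$, that carries a loop of non-zero index about $z$. Some simple cycle of this graph also has non-zero index. Let $D$ be the closed Jordan domain that it bounds.

The length metric of $D$ induces the topology of $D$. Indeed, if a short geodesic between two points of $D$ leaves $D$, we may replace the part between its first and last points on the rectifiable curve $\partial D$ by a short subarc of $\partial D$. Hence the double of $D$ along $\partial D$ is a geodesic sphere, and its metric agrees with the original length metric near $z$. Theorem \ref{main} gives a Lipschitz homeomorphism $h$ of the double onto $\Sp^2$. The preimage of a small round disk about $h(z)$ is the required neighborhood.
\end{proof}

Similarly, an Ahlfors $2$-regular, linearly locally contractible sphere is quasiconvex \cite{Se1}, so it admits a Lipschitz homeomorphism onto $\Sp^2$. The same is true almost surely of the Brownian sphere, which is a geodesic $2$-sphere of Hausdorff dimension four \cite{LP}. Some hypothesis on the metric is nevertheless required.

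\begin{proposition}\label{example}
There is a metric space homeomorphic to $\Sp^2$ that admits no Lipschitz homeomorphism onto $\Sp^2$.
\end{proposition}

\begin{proof}
For $k\geq1$, let $\mathcal P_k$ be a finite cover of $[1/3,2/3]$ by intervals $[a,b]\subset[0,1]$ of length less than $1/k$. Choose all endpoints, for all $k$, to be distinct. Identifying the two endpoints of each interval in $\bigcup_{k\geq j}\mathcal P_k$ defines a closed equivalence relation on $[0,1]$, so the quotient is metrizable. Let $d_j$ be the pullback of a metric on the quotient that is bounded by one.

For a summable sequence $w_j>0$, the function $d=\sum w_jd_j$ is a continuous metric, so $A=([0,1],d)$ is an arc. If $[a,b]\in\mathcal P_k$, then $d(a,b)\leq\sum_{j>k}w_j$. We let $w_j$ decrease so quickly that
$$\lim_{k\to\infty}\sum_{[a,b]\in\mathcal P_k}d(a,b)=0.$$
Then every non-decreasing Lipschitz function on $A$ is constant on $[1/3,2/3]$.

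Let $X$ be the boundary sphere of $A\times\overline{\mathbb D}$, with the sum metric. A Lipschitz homeomorphism $X\to\Sp^2$, followed by stereographic projection from the image of $(1,0)$, gives a Lipschitz embedding $F\colon A\times\Sp^1\to\mathbb C$. The area $\alpha(a)$ enclosed by the rectifiable Jordan curve $F_a=F(a,\cdot)$ is strictly increasing in $a$. However, Green's formula and integration by parts give
$$|\alpha(a)-\alpha(b)|\leq\frac12\left|\int_{\Sp^1}\overline{(F_a-F_b)}\,d(F_a+F_b)\right|\leq Cd(a,b).$$
This is a contradiction.
\end{proof}

\section{Notation and preliminary results}

From now on, $M$ is a closed connected Riemannian surface and $X$ is a geodesic space homeomorphic to $M$.

\subsection{Geodesic spaces}

We write $d$ for all metrics, and $\dist(f,g)$ for the uniform distance between two maps. We use without comment that a locally Lipschitz map on a compact metric space is Lipschitz. By McShane's theorem, a real-valued Lipschitz function on a subset of a metric space extends to the whole space with the same constant.

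\begin{lemma}\label{paste}
If a geodesic space is covered by finitely many closed sets, and a map $g$ is $\Lambda$-Lipschitz on each of them, then $g$ is $\Lambda$-Lipschitz.
\end{lemma}

\begin{proof}
Follow a geodesic from $x$ to $y$. At any point $z\neq y$ of it, one of the sets contains both $z$ and points beyond $z$. Move to the last point of the geodesic in that set. No set is used twice, so we reach $y$ in finitely many moves. Now add the estimates for these moves.
\end{proof}

A \emph{geodesic graph} in $X$ is a finite union of geodesic segments, called edges, that meet only at their endpoints.

\begin{lemma}\label{graph}
For each $\eta>0$ there is a geodesic graph $\Gamma\subset X$ such that every compact connected set meeting $\Gamma$ in at most one point has diameter less than $\eta$.
\end{lemma}

\begin{proof}
We begin with a standard device (cf.\ \cite{CR}). Given a geodesic graph $\Gamma_0$ and a geodesic $\gamma$, follow $\gamma$ until it first meets an edge $e$, and then follow $e$ to the last point of $\gamma$ on $e$. Continue in the same way with the remaining edges. This gives a geodesic $\gamma'$ with the same endpoints as $\gamma$, such that $\Gamma_0\cup\gamma'$ is a geodesic graph after subdivision.

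Cover $X$ by finitely many closed topological disks $D_i$, each contained in an open set $U_i\cong\R^2$ of diameter less than $\eta/3$. Choose a loop in $U_i\setminus D_i$ that winds around $D_i$. Subdivide it so finely that, on replacing the pieces by any geodesics with the same endpoints, we again obtain such a loop. Choosing these geodesics one at a time, we may arrange that their union $\Gamma$ is a geodesic graph.

The points of $U_i$ about which the $i$th loop has non-zero index form a relatively compact open subset of $U_i$, which contains $D_i$ and has its boundary in $\Gamma$. So connected subsets of $X\setminus\Gamma$ have diameter less than $\eta/3$. If a compact connected set $F$ meets $\Gamma$ only at $z$, then each component of $F\setminus\{z\}$ has $z$ in its closure. Hence $\diam F\leq2\eta/3$.
\end{proof}

\subsection{Monotone maps}

\begin{definition}
A continuous map between compact metric spaces is \emph{monotone} if all of its fibers are non-empty and connected. For a monotone map $f\colon X\to M$ and $\eta>0$, set
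$$S_\eta(f)=\{y\in M:\diam f\inv(y)\geq\eta\}.$$
\end{definition}

Preimages of connected sets under monotone maps are connected, so compositions of monotone maps are monotone. The set $S_\eta(f)$ is compact. If it is empty, then by compactness there is $s>0$ such that
\begin{equation}\label{sep}
d(f(x),f(x'))\geq s\quad\text{whenever}\quad d(x,x')\geq\eta.
\end{equation}

We use the following classical theorem, which has its origin in the work of R.~L.~Moore.

\begin{theorem}[Youngs, Siebenmann]\label{youngs}
Let $f\colon X\to M$ be monotone, let $V\subset M$ be open, and let $\ep>0$. There is a monotone map $f_1\colon X\to M$ with $\dist(f,f_1)<\ep$ that agrees with $f$ outside $f\inv(V)$ and maps $f\inv(V)$ homeomorphically onto $V$.
\end{theorem}

Indeed, $f$ is a uniform limit of homeomorphisms \cite{Yo}, so its fibers are cellular. The proper cellular map $f\inv(V)\to V$ of surfaces can be approximated by homeomorphisms within any positive continuous error; see \cite{Si} and \cite[Section 25]{Da}. It suffices to take an error less than $\ep$ that tends to zero at the boundary of $f\inv(V)$.

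A \emph{cell} is a subset of $M$ homeomorphic to a closed disk.

\begin{remark}\label{reparam}
Let $C_1,\dots,C_k$ be cells with disjoint interiors. An \emph{inner edge} is an arc lying in the boundaries of two of the cells, such that these two cells together form a neighborhood of each interior point of the arc. Suppose we are given finitely many inner edges that meet only at endpoints, and a monotone self-map of each that fixes its endpoints. Extend these maps by the identity to the rest of $M\setminus\bigcup\inte C_j$. Then extend radially to each $C_j$, identified with the unit disk. The result is a monotone map $c\colon M\to M$ with $c(C_j)=C_j$ and $c\inv(\inte C_j)=\inte C_j$ for all $j$.
\end{remark}

\subsection{Contracting sets of small length}

By a disk in $M$ we mean a metric ball.

\begin{lemma}\label{shrink}
For each $\ep>0$ there is $s>0$ with the following property. Let $D_1,\dots,D_k\subset M$ be closed disks whose radii sum to at most $s$, and let $\delta>0$. Then there is a $(1+\ep)$-Lipschitz homeomorphism $\theta$ of $M$ with $\dist(\theta,\mathrm{id})<\ep$ that is $\delta$-Lipschitz on each $D_i$.
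\end{lemma}

\begin{proof}
In polar coordinates about a point, the metric of $M$ is $dt^2+J(t,\vartheta)^2d\vartheta^2$. Choose $R$ less than the injectivity radius, and so small that disks of radius at most $R$ are convex and that, for $t\leq R$, the function $J$ is increasing in $t$ and satisfies $t/2\leq J\leq2t$.

Let $r\leq R/2$ and $0<\mu<1$. Consider the radial homeomorphism that sends $t$ to $\mu t$ for $t\leq r$, is affine in $t$ for $r\leq t\leq R$, and is the identity elsewhere. It is $(1+2r/R)$-Lipschitz, moves points by at most $r$, and is $4\mu$-Lipschitz on the disk of radius $r$.

Let $D_i$ have center $p_i$ and radius $r_i$. Define $\theta_i$ inductively to be such a map with $r=2r_i$, centered at $\theta_{i-1}\circ\dots\circ\theta_1(p_i)$. Choose $s$ so that $2s<\min\{\ep,R/2\}$ and $e^{4s/R}\leq\min\{2,1+\ep\}$. The product of the constants $1+4r_i/R$ is at most $e^{4s/R}$. Hence $\theta_{i-1}\circ\dots\circ\theta_1(D_i)$ lies in the disk contracted by $\theta_i$. The map $\theta=\theta_k\circ\dots\circ\theta_1$ is therefore $8\mu$-Lipschitz on each $D_i$, and it has the required properties if $8\mu\leq\delta$.
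\end{proof}

\section{Approximation by Lipschitz homeomorphisms}

A compact quasiconvex space becomes geodesic after a bi-Lipschitz change of metric. Thus Theorem \ref{main} is contained in the following result.

\begin{theorem}\label{approx}
Let $X$ be a geodesic space homeomorphic to a closed Riemannian surface $M$. Let $f\colon X\to M$ be monotone, and let $\ep>0$.
\begin{itemize}
\item[(i)] There is a Lipschitz homeomorphism $h\colon X\to M$ with $\dist(f,h)<\ep$.
\item[(ii)] If $f$ is $L$-Lipschitz, then $h$ can be chosen to be $(L+\ep)$-Lipschitz.
\end{itemize}
\end{theorem}

\subsection{An extremal problem}

We first show that a Lipschitz filling of a convex cell can be made monotone without increasing its Lipschitz constant.

\begin{proposition}\label{cell}
Let $f\colon X\to M$ be monotone, let $C\subset M$ be a cell, and let $\phi$ be a homeomorphism of $C$ onto a convex subset of $\R^2$. Set $O=f\inv(\inte C)$, and suppose that $\phi\circ f|_{\partial O}$ extends to a $\Lambda$-Lipschitz map $\overline O\to\R^2$. Then there is a monotone map $g\colon X\to M$ such that $g=f$ outside $O$, $g(\overline O)\subset C$, and $\phi\circ g$ is $\Lambda$-Lipschitz on $\overline O$.
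\end{proposition}

\begin{proof}
By the Schoenflies theorem, $\phi$ extends to a homeomorphism of an open neighborhood $V$ of $C$ onto $\R^2$. We use it to identify $V$ with $\R^2$. The set $\Omega=f\inv(V)$ is homeomorphic to the plane by Theorem \ref{youngs}.

Let $\mathcal A$ be the set of $\Lambda$-Lipschitz maps $u\colon\overline O\to C$ that agree with $f$ on $\partial O$. It is non-empty, as we may compose the given extension with the nearest point projection onto $C$. It is compact by the Arzel\`a--Ascoli theorem.

Fix a countable dense subset of $O$. For each pair of its points that can be joined by a geodesic lying in $O$, choose one such geodesic. List the chosen geodesics as constant speed paths $\gamma_k\colon[0,1]\to O$, and set
$$\sigma(u)=\sum_{k}2^{-k}\int_0^1|(u\circ\gamma_k)'|^2\,dt.$$
This functional is finite and lower semicontinuous on $\mathcal A$. Let $u$ be a minimizer, and let $g$ equal $u$ on $\overline O$ and $f$ elsewhere. The fibers of $g$ over points outside $C$ are those of $f$. We must show that the fibers over $C$ are non-empty and connected.

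\medskip\noindent\textit{Step 1: If $H\subset\R^2$ is an open half-plane, then no component of $g\inv(H)$ is contained in $O$.}

Suppose that $U$ is such a component. It is open, its boundary is non-empty, and $u(\partial U)$ lies in the compact convex set $C\setminus H$. Let $P$ be the nearest point projection onto $C\setminus H$. Define $\tilde u=P\circ u$ on $U$, and $\tilde u=u$ on $\overline O\setminus U$. A geodesic from $x\in U$ to $x'\in\overline O\setminus U$ contains a point $z\in\partial U$, at which $Pu(z)=u(z)$. Thus
$$|\tilde u(x)-\tilde u(x')|\leq\Lambda d(x,z)+\Lambda d(z,x')=\Lambda d(x,x'),$$
and it follows that $\tilde u\in\mathcal A$.

Set $v=u-P\circ u$. The projection onto a convex set satisfies
$$|Pa-Pb|^2+|(a-Pa)-(b-Pb)|^2\leq|a-b|^2.$$
Therefore
$$|(\tilde u\circ\gamma_k)'|^2+|(v\circ\gamma_k)'|^2\leq|(u\circ\gamma_k)'|^2$$
almost everywhere on $\gamma_k\inv(U)$. At almost all other parameters, $\tilde u\circ\gamma_k$ and $u\circ\gamma_k$ have the same derivative.

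The function $v$ vanishes on $\partial U$ and nowhere on the connected set $U$, so it is not locally constant on $U$. Hence there is a ball $B(x,3r)\subset U$ such that $v$ takes different values at two points of the dense set in $B(x,r)$. The geodesic $\gamma_k$ joining these points lies in $U$, and $v\circ\gamma_k$ is not constant. This gives $\sigma(\tilde u)<\sigma(u)$, a contradiction.

\medskip\noindent\textit{Step 2: For each open half-plane $H$, the set $g\inv(H)$ is connected and simply connected.}

Each point of $H\setminus\inte C$ is the origin of a ray in $H\setminus\inte C$, because $C$ is convex and any two closed half-circles of directions meet. It follows that $H\setminus\inte C$ is connected. Hence so is
$$g\inv(H)\setminus O=f\inv(H\setminus\inte C).$$
By Step 1, $g\inv(H)$ is connected. It is not relatively compact in $\Omega$, since its image is unbounded.

Now let $H'$ run through the open half-planes containing $\R^2\setminus H$. The closures of the sets $g\inv(H')$ in the sphere $\Omega\cup\{\infty\}$ are nested compact connected sets containing $\infty$. Their intersection is the complement of $g\inv(H)$ in this sphere. The complement is therefore connected, and $g\inv(H)$ is simply connected.

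\medskip\noindent\textit{Step 3: For each $p\in C$, the fiber $F=g\inv(p)$ is non-empty and connected.}

Let $R_\vartheta$ be the closed ray from $p$ in the direction $\vartheta$. Set $Y=\Omega\setminus F$ and $Y_\vartheta=\Omega\setminus g\inv(R_\vartheta)$. The complement of $R_\vartheta$ is a union of three open half-planes, one of which meets each of the others outside $C$. So $Y_\vartheta$ is connected by Step 2.

We have $Y=Y_\vartheta\cup Y_{\vartheta+\pi}$. By Step 2, the intersection $Y_\vartheta\cap Y_{\vartheta+\pi}$ has two components, both simply connected, lying over the two sides of the line $R_\vartheta\cup R_{\vartheta+\pi}$. The Mayer--Vietoris sequence reduces to
$$0\to H_1(Y_\vartheta)\oplus H_1(Y_{\vartheta+\pi})\to H_1(Y)\to\Z\to0.$$
By naturality, the map onto $\Z$ is, up to sign, $g_*\colon H_1(Y)\to H_1(\R^2\setminus\{p\})$.

Let $I_\vartheta$ be the image of $H_1(Y_\vartheta)$ in $H_1(Y)$, and let $a\in\ker g_*$. For each $\vartheta$ there is a unique decomposition
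$$a=a_\vartheta+a_{\vartheta+\pi},\qquad a_\vartheta\in I_\vartheta,\quad a_{\vartheta+\pi}\in I_{\vartheta+\pi}.$$
A cycle in $Y_\vartheta$ has compact support, so it also lies in $Y_{\vartheta'}$ for all $\vartheta'$ near $\vartheta$. By uniqueness, $a_\vartheta$ is a locally constant function of $\vartheta$, and hence is constant. Then $a_\vartheta=a_{\vartheta+\pi}$ belongs to $I_\vartheta\cap I_{\vartheta+\pi}=0$, and $a=0$.

We conclude that $H_1(\Omega\setminus F)\cong\Z$. By Alexander duality, this group is isomorphic to the group of locally constant integer-valued functions on the compact set $F$. Thus $F$ is non-empty and connected.
\end{proof}

Proposition \ref{cell} may be applied in succession to several cells with disjoint interiors. Filling one cell changes neither the sets $O$ belonging to the other cells nor the values of the map on their closures.

\subsection{Lipschitz maps with small fibers}

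The next result removes all large fibers, but gives no bound on the Lipschitz constant.

\begin{proposition}\label{small}
Let $f\colon X\to M$ be monotone, let $\eta,\ep>0$, and let $W\subset M$ be an open set containing $S_\eta(f)$. Assume that $f$ is Lipschitz or that $W=M$. Then there is a Lipschitz monotone map $g\colon X\to M$ such that
\begin{itemize}
\item[(i)] $S_\eta(g)=\emptyset$ and $\dist(f,g)<\ep$,
\item[(ii)] $g=f$ outside $f\inv(W)$, and $g(f\inv(W))\subset W$.
\end{itemize}
\end{proposition}

\begin{proof}
Choose an open set $V$ with $S_\eta(f)\subset V\subset\overline V\subset W$, taking $V=M$ if $W=M$. Let $f_1$ be given by Theorem \ref{youngs}, with $\dist(f,f_1)<\ep/2$. Then $S_\eta(f_1)=\emptyset$, so $f_1$ satisfies \eqref{sep} for some $s<\ep$.

Take a smooth triangulation of $M$ of mesh less than $s/4$, so fine that the triangles $C_1,\dots,C_k$ that meet $\overline V$ lie in $W$. Let $\mathcal E$ be the set of edges that meet $\overline V$. These are inner edges in the sense of Remark \ref{reparam}. The set $E=M\setminus\bigcup\inte C_j$ is the union of these edges and a subcomplex $E_0$ disjoint from $\overline V$.

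For each edge $e\in\mathcal E$ that meets $V$, choose an open disk $U_e\subset V$ of diameter less than $s/4$ about an interior point of $e$. We take these disks to be small and pairwise disjoint. Choose a geodesic segment $\gamma_e\subset f_1\inv(U_e)$, and a subarc $e'\subset U_e$ of the interior of $e$. Then $f_1(\gamma_e)$ is an arc in $U_e$. By the Schoenflies theorem, a homeomorphism supported in $U_e$ carries this arc onto $e'$ with any prescribed parameterization. Composing $f_1$ with such homeomorphisms, we obtain a monotone map $f_2$ that sends each $\gamma_e=f_2\inv(e')$ onto $e'$ with constant speed.

If $e\in\mathcal E$ does not meet $V$, then $f$ is Lipschitz and $f_2=f$ on $f_2\inv(e)$. In this case let $e'$ be any subarc of the interior of $e$. Thus $f_2$ is Lipschitz on $f_2\inv(e')$ for every $e\in\mathcal E$.

Choose a subarc $e''$ of the interior of $e'$. Map $e$ onto itself by stretching $e''$ linearly over $e$ and collapsing the rest to the endpoints. Let $c\colon M\to M$ be the extension given by Remark \ref{reparam}. It is piecewise linear on $E$, and hence Lipschitz there.

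We claim that the monotone map $c\circ f_2$ is locally Lipschitz, and hence Lipschitz, on $\Sigma=f_2\inv(E)$. Let $x\in\Sigma$. If $f_2(x)\in E_0$, then $f$ is Lipschitz and $f_2=f$ near $x$. If $f_2(x)\in e''$ for some $e\in\mathcal E$, then a neighborhood of $x$ in $\Sigma$ lies in $f_2\inv(e')$. In all other cases $c\circ f_2$ is constant on a neighborhood of $x$ in $\Sigma$. This proves the claim.

Each $C_j$ is bi-Lipschitz to a Euclidean triangle, and the set
$$O_j=(c\circ f_2)\inv(\inte C_j)=f_2\inv(\inte C_j)$$
has its boundary in $\Sigma$. By McShane's theorem, we may apply Proposition \ref{cell} to $c\circ f_2$ and to each $C_j$ in turn. The resulting monotone map $g$ is Lipschitz on $\Sigma$ and on each $\overline{O_j}$, so it is Lipschitz by Lemma \ref{paste}.

Condition (ii) holds by construction. For every $x$, the points $g(x)$ and $f_2(x)$ lie in a common triangle. Hence $\dist(g,f_1)<s/2$. Together with \eqref{sep} for $f_1$, this gives (i).
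\end{proof}

\subsection{Opening a slit}

In this subsection, $f\colon X\to M$ is an $L$-Lipschitz monotone map and $\Gamma\subset X$ is a geodesic graph. We denote one-dimensional Hausdorff measure by $\Hm^1$.

\begin{definition}
A point $y\in f(\Gamma)$ is \emph{regular} if $\Gamma\cap f\inv(y)$ is finite and contains no vertex, and if the derivatives of $f$ along $\Gamma$ at the points of this set exist, are non-zero, and are parallel to one another.
\end{definition}

\begin{lemma}\label{regular}
$\Hm^1$-almost every point of $f(\Gamma)$ is regular.
\end{lemma}

\begin{proof}
Apply the area formula to the finitely many Lipschitz paths making up $f|_\Gamma$. It shows that almost every value is taken finitely many times, and only at interior points of edges where the derivative exists and is non-zero. A pair of points with the same image and linearly independent derivatives is isolated in the set $\{(z,z')\in\Gamma\times\Gamma:f(z)=f(z')\}$. So there are only countably many such pairs.
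\end{proof}

Near a regular point, the map $f$ lays finitely many strands of $\Gamma$ almost along a single segment. We now pull these strands apart.

\begin{proposition}\label{slit}
Let $y$ be regular, and let $0<\tau<1/10$. For all sufficiently small $r>0$, the closed disk $B$ of radius $(1+\tau)r$ about $y$ has the following property. There is a monotone $(1+3\tau)L$-Lipschitz map $g\colon X\to M$ such that
\begin{itemize}
\item[(i)] $g=f$ outside $f\inv(\inte B)$, and $g\inv(B)=f\inv(B)$,
\item[(ii)] for every $p\in B$ outside two disks of radius $7\tau r$, the fiber $g\inv(p)$ meets $\Gamma$ in at most one point.
\end{itemize}
\end{proposition}

\begin{proof}
Multiply the metrics of $X$ and $M$ by $1/r$. Use normal coordinates about $y$ in which the derivatives of $f$ along $\Gamma$ are horizontal. By regularity, there are numbers $\lambda_1,\dots,\lambda_m\in(0,L]$ independent of $r$, and a positive quantity $\omega$ tending to zero with $r$, such that the following hold for small $r$.
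\begin{itemize}
\item[(a)] The coordinates are $(1+\omega)$-bi-Lipschitz on the disk of radius $3$.
\item[(b)] The set $\Gamma\cap f\inv(B)$ is covered by unit speed geodesics $\gamma_j\colon[-2/\lambda_j,2/\lambda_j]\to\Gamma$, $1\leq j\leq m$, at mutual distance at least $1/L$, which satisfy
\begin{equation}\label{linear}
|f(\gamma_j(t))-(\lambda_jt,0)|\leq\omega.
\end{equation}
\end{itemize}
Put $\rho=\tau^2$. We assume $\omega<\rho/4$. All further conditions on $\omega$ will depend only on $\tau$, $L$, and the $\lambda_j$. We will also use a small parameter $\delta\in(0,1)$, which is chosen after $r$.

\medskip\noindent\textit{Step 1: The deformation of the target.}

Let $I$ be the segment with endpoints $q_\pm=(\pm1,0)$, and let $N$ be its open Euclidean $\rho$-neighborhood. The boundary of $N$ consists of two horizontal sides and two half-circles. Set $\chi(t)=\max\{-1,\min\{1,t\}\}$, so that $Pz=(\chi(z_1),0)$ is the projection of $z=(z_1,z_2)$ onto $I$.

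Let $\psi$ be the continuous function that vanishes on $[0,\rho]$, is affine on $[\rho,\tau]$, and satisfies $\psi(t)=t$ for $t\geq\tau$. The map
$$\kappa_0(z)=Pz+\psi(|z-Pz|)\frac{z-Pz}{|z-Pz|},$$
understood to be the identity on $I$, collapses $\overline N$ onto $I$ and is $(1-\tau)\inv$-Lipschitz. With $\|\cdot\|_1$ denoting the $\ell^1$ norm, define
$$\kappa(z)=\kappa_0(z)+\Bigl(0,\ \delta\,\chi(z_2/\rho)\max\{1-\|\kappa_0(z)\|_1,0\}\Bigr),$$
and consider the thin rhombus
$$\Delta=\{z:|z_2|\leq\delta(1-|z_1|)\}.$$
The map $\kappa$ sends $\R^2\setminus N$ onto $\R^2\setminus\inte\Delta$. It is injective on this set, except that the two closed half-circles of $\partial N$ are collapsed to $q_\pm$. On $\partial N$ we have
\begin{equation}\label{boundary}
\kappa(z)=\bigl(\chi(z_1),\ \delta\,\chi(z_2/\rho)(1-|\chi(z_1)|)\bigr).
\end{equation}
Since $\kappa$ is the identity outside $\inte B$, we may regard it as a self-map of $M$. If $\omega$ and $\delta$ are small, it is $(1+2\tau)$-Lipschitz in both the Euclidean and the Riemannian metric.

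\medskip\noindent\textit{Step 2: A monotone map that separates the strands.}

Let $(\alpha_j,\beta_j)$ be the component of $(f\circ\gamma_j)\inv(N)$ containing $0$, and set $J_j=\gamma_j([\alpha_j,\beta_j])$. By \eqref{linear},
\begin{equation}\label{ends}
|\lambda_j\beta_j-(1+\rho)|\leq\omega\quad\text{and}\quad|\lambda_j\alpha_j+(1+\rho)|\leq\omega.
\end{equation}
So $f$ sends the two endpoints of $J_j$ to interior points of the two half-circles.

Apply Theorem \ref{youngs} with $V=N$ to obtain $f_1$. Collapsing each of the half-circles to a point turns $\overline N$ into a closed disk $N^*$, and $\kappa$ induces a homeomorphism of $\partial N^*$ onto $\partial\Delta$. The arcs $f_1(J_j)$ become crosscuts of $N^*$ that have the same two endpoints and are otherwise disjoint. They divide $N^*$ into $m+1$ closed disks. We renumber the arcs from bottom to top.

For $0\leq j\leq m+1$, put $c_j=-1+2j/(m+1)$ and
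$$A_j(t)=\bigl(t,\ \delta c_j(1-|t|)\bigr),\qquad -1\leq t\leq1.$$
The arcs $A_j$ divide $\Delta$ into cells $C_0,\dots,C_m$, where $C_j$ lies between $A_j$ and $A_{j+1}$. By the Schoenflies theorem, the homeomorphism $\partial N^*\to\partial\Delta$ extends to a homeomorphism $N^*\to\Delta$ that takes the $j$th crosscut onto $A_j$. Using this over $\overline N$ and $\kappa$ elsewhere, we obtain a monotone self-map of $M$. Compose it with $f_1$, and then reparameterize the inner edges $A_1,\dots,A_m$ as in Remark \ref{reparam}. This gives a monotone map $G\colon X\to M$ such that
\begin{equation}\label{values}
\begin{aligned}
G&=\kappa\circ f&&\text{outside }f\inv(N),\\
G(\gamma_j(t))&=A_j(\chi(\lambda_jt))&&\text{for }\alpha_j\leq t\leq\beta_j.
\end{aligned}
\end{equation}
The sets $O_j=G\inv(\inte C_j)$ partition $f\inv(N)\setminus\bigcup J_j$. Their boundaries lie in the compact set
$$\Sigma=f\inv(\partial N)\cup J_1\cup\dots\cup J_m.$$

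\medskip\noindent\textit{Step 3: The Lipschitz constant of $G$ on $\Sigma$.}

By \eqref{boundary} and \eqref{values}, we may write $G|_\Sigma=(a,\delta b)$, where the functions $a$ and $b$ do not depend on $\delta$.

The function $b$ is Lipschitz on $f\inv(\partial N)$ and on each $J_j$. These sets meet only at the endpoints of the $J_j$, and $b$ vanishes on a neighborhood in $\Sigma$ of each endpoint. So $b$ is locally Lipschitz, and hence is $K$-Lipschitz for some $K$ independent of $\delta$.

We claim that $a$ is $(1+\tau)L$-Lipschitz. On $J_j$ it is $\lambda_j$-Lipschitz, since $\gamma_j$ is a geodesic. Let $a_0$ be the first coordinate of $P\circ f$. It is $(1+\omega)L$-Lipschitz on $\Sigma$, and $|a-a_0|\leq\omega$ by \eqref{linear}. Moreover, $a(x)=a_0(x)$ unless $x=\gamma_j(t)$ with $|\lambda_jt|\leq1+\omega$. For such a point, $f(x)$ lies within $2\omega<\rho/2$ of $I$. Hence $x$ is at distance at least $\rho/(4L)$ from $f\inv(\partial N)$, and by (b) also from the other strands. For $x'\in\Sigma\setminus J_j$ we obtain
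$$|a(x)-a(x')|\leq(1+\omega)Ld(x,x')+2\omega\leq\left(1+\omega+\frac{8\omega}{\rho}\right)Ld(x,x').$$
The claim follows for small $\omega$.

Applying McShane's theorem to each coordinate, we see that $G|_\Sigma$ extends to a map $X\to\R^2$ with Lipschitz constant at most $(1+\tau)L+\delta K$.

\medskip\noindent\textit{Step 4: Filling the cells.}

The shear $\phi_j(z)=(z_1,\ z_2-\delta c_j(1-|z_1|))$ is a $(1+\delta)$-bi-Lipschitz map of the plane, and it takes $C_j$ onto a triangle. Apply Proposition \ref{cell} to $G$ and to each pair $(C_j,\phi_j)$ in turn. We obtain a monotone map $g$ that still has the values \eqref{values}, sends $f\inv(N)$ into $\Delta$, and has Euclidean Lipschitz constant at most
$$(1+\delta)^2\bigl((1+\tau)L+\delta K\bigr)$$
on $\Sigma$ and on each $\overline{O_j}$. Choose $\delta$ so that this is at most $(1+2\tau)L$. By (a), Step 1, and Lemma \ref{paste}, the map $g\colon X\to M$ is $(1+3\tau)L$-Lipschitz. It satisfies (i) by construction.

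It remains to verify (ii). Every point of $\Gamma\cap g\inv(B)$ has the form $x=\gamma_j(t)$ with $|\lambda_jt|\leq1+2\tau$. By \eqref{values}, $g$ is injective on the set of all such points with $|\lambda_jt|<1$. Suppose that $1\leq\lambda_jt\leq1+2\tau$. There are three possibilities.
\begin{itemize}
\item If $t\leq\beta_j$, then $g(x)=q_+$.
\item If $f(x)\notin N$, then $|g(x)-q_+|=|\kappa(f(x))-\kappa(q_+)|\leq6\tau$.
\item If $t>\beta_j$ and $f(x)\in N$, then $t-\beta_j\leq2\omega/\lambda_j$ by \eqref{linear} and \eqref{ends}. As $g$ is $2L$-Lipschitz and $g(\gamma_j(\beta_j))=q_+$, we have $|g(x)-q_+|\leq\tau$ for small $\omega$.
\end{itemize}
The case $\lambda_jt\leq-1$ is symmetric. Thus (ii) holds, after undoing the rescaling, with the disks centered at $q_\pm$.
\end{proof}

\subsection{The proof of Theorem \ref{approx}}

We now combine the two constructions to remove the large fibers at an arbitrarily small cost.

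\begin{proposition}\label{step}
Let $f\colon X\to M$ be monotone and $L$-Lipschitz, and let $\eta,\ep>0$. Then there is a monotone $(L+\ep)$-Lipschitz map $g\colon X\to M$ with $\dist(f,g)<\ep$ and $S_\eta(g)=\emptyset$.
\end{proposition}

\begin{proof}
Choose $0<\ep'<\ep/3$ with $(1+\ep')^2L\leq L+\ep$, and let $s$ be the number that Lemma \ref{shrink} provides for $\ep'$. Let $\Gamma$ be the graph that Lemma \ref{graph} provides for $\eta$. Then $S_\eta(f)\subset f(\Gamma)$, and $\ell=\Hm^1(f(\Gamma))$ is finite. Choose $0<\tau<1/10$ so that
$$3\tau\leq\ep'\quad\text{and}\quad(2+14\ell)\tau\leq s.$$

Consider the disks $B$ to which Proposition \ref{slit} applies. We retain only those with $\diam B<\ep'$ and $\Hm^1(f(\Gamma)\cap B)\geq r$. The latter condition holds for small $r$, because $f(\Gamma)$ contains a non-constant path through each regular point. By Lemma \ref{regular} and the Vitali covering theorem for Radon measures, there are finitely many disjoint such disks $B_1,\dots,B_k$, with parameters $r_1,\dots,r_k$, such that
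$$\Hm^1\Bigl(f(\Gamma)\setminus\bigcup B_i\Bigr)<\tau.$$
Disjointness gives $\sum r_i\leq\ell$.

Let $g_1$ agree on each $f\inv(B_i)$ with the map given by Proposition \ref{slit}, and with $f$ elsewhere. It is monotone and satisfies $\dist(f,g_1)<\ep'$. By Lemma \ref{paste}, it is $(1+\ep')L$-Lipschitz. By the choice of $\Gamma$, the set $S_\eta(g_1)$ is contained in the union of $f(\Gamma)\setminus\bigcup B_i$ and, for each $i$, two disks of radius $7\tau r_i$. Being compact, it is covered by finitely many open disks $D_1,\dots,D_n$ whose radii sum to at most $2\tau+14\tau\ell\leq s$.

Apply Proposition \ref{small} to $g_1$ with $W=\bigcup D_i$. This gives a monotone map $g_2$ with $S_\eta(g_2)=\emptyset$ and $\dist(g_1,g_2)<\ep'$, which is $\Lambda$-Lipschitz for some $\Lambda$. Let $\theta$ be the homeomorphism given by Lemma \ref{shrink} for the disks $\overline{D_i}$, with $\delta=L/\Lambda$. Set $g=\theta\circ g_2$.

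The map $g$ has the same fibers as $g_2$, and $\dist(f,g)<3\ep'<\ep$. On $X\setminus g_1\inv(W)$ it equals $\theta\circ g_1$, and so it is $(1+\ep')^2L$-Lipschitz there. On each set $g_2\inv(\overline{D_i})$ it is $L$-Lipschitz. These closed sets cover $X$ by Proposition \ref{small}(ii), so Lemma \ref{paste} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{approx}]
By Proposition \ref{small} with $W=M$, every monotone map is a uniform limit of Lipschitz monotone maps. It therefore suffices to prove (ii).

Set $f_0=f$ and $s_0=\ep$. Suppose that $f_{k-1}$ and $s_0,\dots,s_{k-1}>0$ have been chosen, and that the Lipschitz constant of $f_{k-1}$ is less than $L+\ep$. Proposition \ref{step} gives a monotone map $f_k$, again with Lipschitz constant less than $L+\ep$, such that $S_{1/k}(f_k)=\emptyset$ and
$$\dist(f_k,f_{k-1})\leq2^{-k-2}\min\{s_0,\dots,s_{k-1}\}.$$
By \eqref{sep}, there is $s_k>0$ such that $d(f_k(x),f_k(x'))\geq s_k$ whenever $d(x,x')\geq1/k$.

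The maps $f_k$ converge uniformly to an $(L+\ep)$-Lipschitz surjection $h\colon X\to M$, and $\dist(h,f_k)\leq s_k/4$ for every $k\geq0$. In particular, $\dist(h,f)<\ep$. If $d(x,x')\geq1/k$, then
$$d(h(x),h(x'))\geq s_k/2>0.$$
Thus $h$ is injective. Since $X$ is compact, $h$ is a homeomorphism.
\end{proof}

\end{document}
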